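\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\En}{\mathcal E}
\newcommand{\p}{\mathsf p}
\newcommand{\e}{\mathsf e}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\DeclareMathOperator*{\avg}{avg}
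\newcommand{\kn}[1]{[\![#1]\!]}

\title[The zero-diffusivity limit]{The zero-diffusivity limit for the random
velocity model with controlled sweeping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 76F25; Secondary 35Q49, 35R60, 60G60}
\keywords{Spontaneous stochasticity, selection principle, anomalous
dissipation, Obukhov--Corrsin law, Richardson dispersion}

\begin{document}

\begin{abstract}
We prove that, in almost every realization of the random H\"older velocity
field studied by Fefferman and Mayboroda, at small Kubo number, the
advection--diffusion equation has a strong limit as the diffusivity tends to
zero, for all data and all initial times. The limit is the only solution of the
transport equation that does not anticipate the future of the velocity. It is
given by a Markov process on the integral curves of the field, with square
integrable transition densities. On every time interval it destroys a positive
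fraction of the variance, uniformly in the datum. We also obtain the exact rate
of convergence and the Obukhov--Corrsin law at the critical exponent.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{History and motivation}

This paper determines what becomes of a passive scalar, and of the particles
that carry it, when molecular diffusion is switched off in the random velocity
field of \cite{JMDSE,FM}. The limit exists in almost every realization, it is
the same for all causal regularizations, and it is irreversible.

A H\"older continuous field $u$ can have many integral curves through one
point. The physical way to choose among them is to add molecular noise,
\begin{equation}\label{eq:sde}
 \mathrm dX_t=u(X_t,t)\dd t+\sqrt{2\mu}\dd B_t,
\end{equation}
and to let $\mu\downarrow0$. Bernard, Gaw\c edzki and Kupiainen \cite{BGK}
found that in the Kraichnan model the trajectories stay random in this limit.
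Gaw\c edzki conjectured in 1999 that this is the rule in turbulence at infinite
Reynolds number: in a fixed typical realization of $u$, the Markov process
\eqref{eq:sde} converges, and the limit has diffuse transition probabilities
(see \cite[Section~II]{FGV}). The conjecture has two halves. The persistence of
randomness is equivalent to anomalous dissipation \cite{DE}. The convergence is
what gives a meaning to \emph{the} scalar at infinite P\'eclet number.

In the Kraichnan model, where the velocity is Gaussian and white in time, both
halves are theorems. Le Jan and Raimond \cite{LJR} constructed the limit by a
Wiener chaos expansion. Its smoothing and dissipative properties are known in
sharp form through the work of Coghi and Maurelli \cite{CM}, Rowan \cite{Ro},
Galeati, Grotto and Maurelli \cite{GGM}, and Drivas, Galeati and Pappalettera
\cite{DGP}. These arguments rest on It\^o calculus and on closed equations for
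correlations, which are lost when the correlation time is positive.

For velocities that are functions of time, anomalous dissipation has been
established in many deterministic constructions, among them
\cite{DEIJ,CCS,AV,HCR,BSW}. Convergence can fail in such constructions.
Colombo, Crippa and Sorella \cite{CCS} and Armstrong and Vicol \cite{AV}
obtain different limits along different sequences of diffusivities, and
\cite{GGS} proves non-selection of trajectories. On the positive side,
Mescolini, Pitcho and Sorella \cite{MPS} prove selection for fields that have
bounded variation away from the initial time.

The model of \cite{JMDSE,FM} is much closer to the physical picture. It has
eddies on all dyadic scales, each living for a fixed fraction $\kappa$ of its
turnover time and swept by the larger ones. For small $\kappa$, Fefferman and
Mayboroda \cite{FM} prove Richardson's law in mean square and bound the
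expected dissipation from below. For a fixed datum they deduce that the
$\limsup$ of the dissipation is positive with positive probability. They point
out that they claim neither probability one, nor a positive $\liminf$ in a
single realization, nor a realization that works for all data. De Lellis
\cite{DL} bounds the scalar in $L^2(\Omega;L^2_tH^\gamma_x)$ for each $\gamma$
below the Obukhov--Corrsin exponent, when $\kappa$ is below a threshold
depending on $\gamma$. These results leave open whether the solutions converge.

We prove both halves of Gaw\c edzki's conjecture for this model. To our
knowledge it is the first model of homogeneous turbulence with finite
correlation times for which this has been done. The selection principle is
causality: the transport equation has infinitely many solutions in almost every
realization, but only one solution is adapted to the past of the velocity. The
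same estimate settles the three points left open in \cite{FM} and reaches the
endpoint exponent in \cite{DL}. We do not need the monotonicity hypothesis (ND)
or the symmetry hypothesis (S) of \cite{FM}. We do need $\kappa$ to be small,
as in \cite{FM,DL}, and we make no claim about solutions of the fluid
equations.

\subsection{The model}

Let $d\ge2$, $0<\alpha<1$, $\beta=1-\alpha$ and $\T^d=\R^d/\Z^d$. Take a
nonzero radial $\psi\in C^4_c(\R^d)$ supported in $\{|x|\le R\}$. Put
$W^\nu=J^\nu\nabla\psi$, where $J^\nu$ runs over the skew-symmetric matrices
$e_{i'}\otimes e_i-e_i\otimes e_{i'}$, $i<i'$. For a Kubo number
$\kappa\in(0,1)$, the size, amplitude, strain rate and lifetime of scale $j$
are
\[
 \ell_j=2^{-j},\qquad A_j=\ell_j^\alpha,\qquad \lambda_j=\ell_j^{-\beta},
 \qquad \tau_j=\kappa2^{-\lceil\beta j\rceil}.
\]
Scales start at the least $j_0\ge0$ with $R\ell_{j_0}\le1/4$. Let $W^\nu_j$ be
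the periodization of $W^\nu(\cdot/\ell_j)$.

A \emph{window} of scale $j$ is an interval $I=[k\tau_j,(k+1)\tau_j)$,
$k\in\Z$. Windows of different scales count as different. The \emph{data} of
$I$ are a shift $\xi$, uniform on $[0,\ell_j)^d$, and coefficients
$\eta^\nu_y$, $y\in\ell_j\Z^d/\Z^d$, with mean zero, variance $\sigma^2>0$ and
values in $[-M,M]$. All shifts and coefficients of all windows are independent.
With $u_{<j}=\sum_{a<j}u_a$, define inductively, for $t\in I$,
\[
 u_j(x,t)=A_j\sum_{y,\nu}\eta^\nu_yW^\nu_j(x-P_y(t)),\qquad
 \dot P_y=u_{<j}(P_y,t),\quad P_y(k\tau_j)=y+\xi .
\]
The velocity is $u=\sum_{j\ge j_0}u_j$. This is the field $u^{(\infty)}$ of
\cite{FM}, defined here for all $t\in\R$. For small $\kappa$ it is
divergence-free and bounded in $L^\infty_tC^\alpha_x$ by a deterministic
constant.

\subsection{Main results}

We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of the
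real space $L^2=L^2(\T^d)$, and $L^2_0$ for its mean-zero subspace. For
$\mu>0$ and $s\le t$, let $U^\mu(t,s)$ be the solution operator on $L^2$ of
\begin{equation}\label{eq:ad}
 \partial_t\theta^\mu+u\cdot\nabla\theta^\mu=\mu\Delta\theta^\mu .
\end{equation}
Its kernel $\p^\mu(s,x;t,y)$ is the transition density of \eqref{eq:sde} in
the given realization of $u$.

\begin{theorem}[Existence of the limit]\label{thm:limit}
There is $\kappa_0>0$, depending only on $d,\alpha,\psi,R,M,\sigma$, such that
for $0<\kappa\le\kappa_0$ there are random operators $U(t,s)$, $s\le t$, for
which the following hold on a single event of probability one.
\begin{enumerate}[(a)]
\item For every $s\in\R$ and every $\theta_0\in L^2$,
\[
 \lim_{\mu\downarrow0}\ \sup_{t\ge s}
 \|U^\mu(t,s)\theta_0-U(t,s)\theta_0\|=0 .
\]
\item For all $s<t$, the operator $U(t,s)$ has a kernel $\p(s,x;t,y)$, and
$\p^\mu(s,\cdot\,;t,\cdot)\to\p(s,\cdot\,;t,\cdot)$ in $L^2(\T^d\times\T^d)$
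as $\mu\downarrow0$.
\end{enumerate}
\end{theorem}

In the remaining theorems $\kappa\le\kappa_0$ is fixed, $U^0=U$, and $c,C>0$
depend only on $d,\alpha,\psi,R,M,\sigma,\kappa$. By (a),
$U(t,r)U(r,s)=U(t,s)$, and $U(\cdot,s)\theta_0$ is continuous in $L^2$. In
particular the limiting dissipation has no atoms in time.

\subsubsection{The selection principle}
Consider the transport equation with a force,
\begin{equation}\label{eq:tr}
 \partial_tw+\dv(uw)=F .
\end{equation}

\begin{definition}\label{def:causal}
Let $(\F_t)$ be any filtration, containing the null sets, such that the data of
the windows starting before $t$ are $\F_t$-measurable and the family of all
other data is independent of $\F_t$. An $L^2$-valued process $w$ on $[s,T]$ is
\emph{causal} if its paths are weakly continuous, $w(t)$ is $\F_t$-measurable,
and $\sup_t\E\|w(t)\|^2<\infty$. It is a \emph{causal solution} with force
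$F\in L^2(\Omega\times(s,T)\times\T^d)$ if, in addition, almost every path
satisfies \eqref{eq:tr} in distributions.
\end{definition}

The filtration may carry randomness other than that of $u$. No regularity and
no energy inequality are required of $w$.

\begin{theorem}[Selection by causality]\label{thm:select}
Let $s<T$ and let $\theta_0\in L^2(\Omega;L^2_0)$ be $\F_s$-measurable.
\begin{enumerate}[(a)]
\item The process $\theta=U(\cdot,s)\theta_0$ is the only causal solution with
$F=0$ and initial value $\theta_0$.
\item Let $\theta_n$ be causal $L^2_0$-valued processes with
$\theta_n(s)=\theta_0$ and $\sup_{n,t}\E\|\theta_n(t)\|^2<\infty$. Suppose
that $\partial_t\theta_n+\dv(u\theta_n)\to0$ in
$L^2(\Omega\times(s,T);H^{-m})$ for some $m$. Then
$\sup_t\E\|\theta_n(t)-\theta(t)\|_{H^{-1}}^2\to0$.
\item Almost surely, on every time interval, \eqref{eq:tr} with $F=0$ has a
nonzero bounded solution with zero initial value.
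\end{enumerate}
\end{theorem}

Part (b) covers truncation or spatial mollification of $u$, combined with any
vanishing ordinary, fractional or higher-order diffusion, or with none. Weak
convergence is all that can hold in this generality, since some of these
approximations conserve the $L^2$ norm.

\subsubsection{Dissipation and regularity}
Put $\Lambda(s,t)=\sup_{0\le\mu\le1}\|U^\mu(t,s)\|_{L^2_0\to L^2_0}$.

\begin{theorem}[Anomalous dissipation]\label{thm:AD}
Almost surely $\Lambda(s,t)<1$ for all $s<t$. Hence, on this event, every
mean-zero solution of \eqref{eq:ad} with $0<\mu\le1$ satisfies
\[
 2\mu\int_s^t\|\nabla\theta^\mu\|^2\ge
 \big(1-\Lambda(s,t)^2\big)\|\theta^\mu(s)\|^2
\]
with a positive constant. Moreover $\E\Lambda(s,t)\le Ce^{-c(t-s)}$.
\end{theorem}

Define the second-order structure function and the diffusive length by
\[
 S_2(f;\ell)=\avg_{|z|\le\ell}\|f(\cdot+z)-f\|^2,\qquad
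 \ell(\mu)=\mu^{1/(1+\alpha)} .
\]

\begin{theorem}[Obukhov--Corrsin law and rate of convergence]\label{thm:OC}
Let $\theta_0\in L^2_0$ be deterministic, $\|\theta_0\|=1$, and let
$\ell_*\in(0,1]$ be such that the frequencies $|k|\le1/\ell_*$ carry at least
half of $\|\theta_0\|^2$. For $0\le\mu\le1$ put
$\theta^\mu=U^\mu(\cdot,0)\theta_0$. Then
\begin{gather}
 c\,\ell^{1-\alpha}\le\int_0^\infty\E S_2(\theta^\mu(t);\ell)\dd t
 \le C\ell^{1-\alpha},\label{eq:OC}\\
 c\,\mu^{\frac{1-\alpha}{1+\alpha}}\le
 \int_0^\infty\E\|\theta^\mu(t)-\theta^0(t)\|^2\dd t
 \le C\mu^{\frac{1-\alpha}{1+\alpha}} .\label{eq:rate}
\end{gather}
The upper bounds hold for all $\mu\in[0,1]$ and $\ell\in(0,1]$. The lower
bound in \eqref{eq:OC} holds for $C\ell(\mu)\le\ell\le\ell_*$, and the one in
\eqref{eq:rate} for $\ell(\mu)\le\ell_*$.
\end{theorem}

For $\alpha=1/3$, \eqref{eq:OC} is the $2/3$ law throughout the inertial
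range. Summing over dyadic $\ell$ recovers the bound of \cite{DL} for every
$\gamma<\beta/2$, with one threshold $\kappa_0$.

\subsubsection{The stochastic flow}
Two particles released from the same point, and moving independently with the
transition densities $\p$, have the spatially averaged mean square distance
\[
 V(s,t)=\iiint\dist(y,y')^2\,\p(s,x;t,y)\,\p(s,x;t,y')\dd y\dd y'\dd x .
\]

\begin{theorem}[Richardson dispersion from a point]\label{thm:rich}
Almost surely, for every $s$, the law of the path \eqref{eq:sde} with $X_s=x$
converges weakly as $\mu\downarrow0$, in measure with respect to $x$. The limit
is the Markov process with transition densities $\p$, and its paths solve
$\dot X=u(X,t)$. For $0<t-s\le1$ and $\varepsilon>0$,
\[
 V(s,t)\le C(t-s)^{2/\beta}\ \text{ a.s.},\qquad
 \PP\big(V(s,t)\le\varepsilon(t-s)^{2/\beta}\big)\le C\varepsilon^{d/2}.
\]
\end{theorem}

\subsection{Outline of the proof}

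\emph{A stability estimate.} Everything follows from one balance law
(Proposition~\ref{prop:balance}). It implies that every mean-zero causal
solution satisfies
\begin{equation}\label{eq:intro}
 \E\|w(t)\|^2_{H^{-\beta/2}}+\int_s^t\E\|w\|^2
 \le C\,\E\|w(s)\|^2_{H^{-\beta/2}}+C\int_s^t\E\|F\|^2_{H^{-\beta}} .
\end{equation}
Thus pure transport obeys, in mean square, the energy estimate of a fractional
heat equation of order $\beta$. Molecular diffusion enters only as a small
force. For Kraichnan noise, a gain of this kind in negative Sobolev norms, and
its use for uniqueness, are due to \cite{CM,GGM}.

\smallskip\noindent
\emph{The observable.} To leading order in $\kappa$, the eddies move variance
from the frequency $k$ to $k-p$ at a rate containing the factor
$|k\wedge p|^2$. This factor turns spherical means in $\R^d$ into spherical
means in $\R^{d+2}$. A radial Fourier weight that is superharmonic in
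$\R^{d+2}$ therefore decreases on average, whatever the wavelet is.

\smallskip\noindent
\emph{The correctors.} The finite lifetimes are handled by the corrected
observable of \cite{FM}. As in \cite{DL}, we use it as a quadratic form and
exploit the vanishing marginals of the error kernels. In \cite{DL} the errors
are absorbed in a Sobolev norm of positive order. Here they must be bounded on
$L^2$ and on negative spaces, and we obtain this from almost orthogonality
between scales.

\smallskip\noindent
\emph{Single realizations.} The balance law shows that the variance lost in
time $h$ is comparable to $S_2(\theta;h^{1/\beta})$: from above always, and
from below with conditional probability at least $c$. A stopping argument then
excludes jumps of the variance. Nash's method \cite{Na}, with \eqref{eq:intro}
in place of the energy inequality, shows that $U(t,s)$ is Hilbert--Schmidt.
The undissipated data therefore form a finite-dimensional space, and each
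further time interval lowers its dimension.

\subsection{Organization and conventions}

Sections~\ref{sec:vel}--\ref{sec:corr} prove the balance law.
Section~\ref{sec:select} constructs $U$ as a weak limit and proves uniqueness.
Section~\ref{sec:OC} treats the structure function,
Sections~\ref{sec:cont} and~\ref{sec:dens} complete
Theorems~\ref{thm:limit} and~\ref{thm:rich}, and Section~\ref{sec:AD} proves
anomalous dissipation.

Up to and including Proposition~\ref{prop:balance}, constants depend only on
$d,\alpha,\psi,R,M,\sigma$. Afterwards they may also depend on $\kappa$. We
write $X\approx Y$ for $cY\le X\le CY$. The Fourier transform is
$\widehat f(k)=\int fe^{-ik\cdot x}$, with $k\in2\pi\Z^d$ on the torus. For
$0\le a\le1$ and $\ell>0$ set $\omega_a(r)=\min(r,r^{-a})$ and
\[
 \|f\|_{-a}^2=\sum_{k\ne0}|k|^{-2a}|\widehat f(k)|^2,\qquad
 |f|_{a,\ell}^2=\sum_{k\ne0}\omega_a(\ell|k|)^2|\widehat f(k)|^2 .
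\]
By Plancherel's theorem, for $L\ge1$,
\begin{equation}\label{eq:S2}
 S_2(f;\ell)\approx|f|_{0,\ell}^2,\qquad
 |f|_{0,\ell}\le|f|_{0,L\ell}\le L|f|_{0,\ell},\qquad
 |f|_{0,\ell}\le\ell\|\nabla f\| .
\end{equation}

\section{Velocity estimates and time reversal}\label{sec:vel}

We take two deterministic facts from \cite[Lemmas 2.1 and 2.2]{FM}. First,
\begin{equation}\label{eq:tau}
 \kappa/2<\tau_j\lambda_j\le\kappa,\qquad\tau_j/\tau_{j+1}\in\{1,2\},
\end{equation}
so the windows are nested. Second, there is $\kappa_*>0$ such that for
$\kappa\le\kappa_*$ the centers $P_y$ of scale $j$ stay $\ell_j/2$-separated.
Hence a bounded number of wavelets of each scale meet at any point. These facts
are stated on $[0,1]$ in \cite{FM}. They hold on $\R$ because the construction
restarts at each multiple of $\tau_{j_0}<1$. We assume $\kappa\le\kappa_*$
from now on.

Write $G=O_j(g;q)$ if $|\nabla^iG|\le Cg\ell_j^{1-i}$ for $0\le i\le q$. Put
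\[
 D_j=\partial_t+u_{\le j}\cdot\nabla,\qquad D=\partial_t+u\cdot\nabla,\qquad
 H_{ab}=\begin{cases}D_bu_b,&a=b,\\ u_a\cdot\nabla u_b,&a>b.\end{cases}
\]
Time derivatives are taken inside windows. Let $\E_I$ denote integration over
the data of the window $I$ alone.

\begin{lemma}\label{lem:vel}
Let $I$ be a window of scale $j$. The field $u_j$ is divergence-free and
extends to a $C^3$ function on $\T^d\times\overline I$. Moreover:
\begin{enumerate}[(V1)]
\item On $I$, the field $u_j$ depends only on the data of $I$ and of the
coarser windows containing $I$.
\item For $t\in\overline I$ and $|z|\le1/4$, we have $\E_Iu_j(x,t)=0$ and
$\E_I[u_j(x,t)\otimes u_j(x-z,t)]=C_j(z)$, where
\[
 C_j(z)=\frac{\sigma^2A_j^2}{(2\pi)^d}\int_{\R^d}|\widehat\psi(p)|^2
 \big(|p|^2\,\mathrm{Id}-p\otimes p\big)e^{ip\cdot z/\ell_j}\dd p .
\]
\item $D_j^{\,i}u_j=O_j(\lambda_j^{i+1};3-i)$ for $i=0,1,2$.
\end{enumerate}
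The same holds for the reversed fields $\overline u_j(x,t)=-u_j(x,-t)$, if each
window is assigned the data of its mirror image.
\end{lemma}

\begin{proof}
On $I$, the centers of all scales up to $j$ solve an autonomous system with
$C^3$ right-hand side. This gives the regularity. Property (V1) follows from
nesting, by induction on $j$.

For (V2) we argue as in \cite[Lemma 6.2]{FM}. We have $P_y(t)=\Psi(y+\xi)$,
where the flow map $\Psi$ of $u_{<j}$ preserves volume and does not depend on
the data of $I$. Averaging over the coefficients, and then over $\xi$, gives
mean zero and the covariance
\[
 \sigma^2A_j^2\ell_j^{-d}\sum_\nu\int_{\T^d}
 W_j^\nu(y)\otimes W_j^\nu(y-z)\dd y .
\]
The integral unfolds to $\R^d$ because $2R\ell_j+|z|<1$. Now use Plancherel's
theorem and $\sum_\nu J^\nu p\otimes J^\nu p=|p|^2\mathrm{Id}-p\otimes p$.

By bounded overlap it suffices to prove (V3) for one term $A_jW$, where
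$W=W^\nu_j(x-P(t))$. The case $i=0$ is clear, as $A_j=\lambda_j\ell_j$. With
$v=u_{\le j}(x,t)-u_{<j}(P(t),t)$,
\[
 D_jW=v\cdot\nabla W,\qquad D_j^2W=D_jv\cdot\nabla W+\nabla^2W[v,v].
\]
Since $\sum_{a\le j}\lambda_a\le C\lambda_j$, we have $v=O_j(\lambda_j;3)$ on
the support of $W$. This gives the case $i=1$. The cases $i=0,1$ imply
\begin{equation}\label{eq:H}
 H_{ab}=O_a(\lambda_a\lambda_b;2),\qquad\text{and}\qquad
 D_au_b=\sum_{c=b}^aH_{cb}\qquad(a\ge b).
\end{equation}
Therefore
\[
 D_jv=\sum_{b\le a<j}\big(H_{ab}(x,t)-H_{ab}(P(t),t)\big)
 +\sum_{b\le j}H_{jb}(x,t)=O_j(\lambda_j^2;1)
\]
on the support of $W$, which gives the case $i=2$. Finally, all the assertions
are invariant under the reversal.
\end{proof}

Below we use only \eqref{eq:tau}, Lemma~\ref{lem:vel} and the independence of
the data of different windows. \emph{Every result therefore also holds for
$\overline u$}, with the filtration generated by the mirrored data.

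Fix $\gamma=3\alpha/4$ and $\gamma'=\gamma+\beta<1$. For an integer $n$ and
$0<\vartheta<1$, put
\[
 [G]_\vartheta=\ell_n^{\vartheta-1}\sup_{0<|z|\le\ell_n}
 \frac{\|G(\cdot+z)-G\|_\infty}{|z|^\vartheta},\qquad
 \e_a=2^{-\alpha(a-n)_+/4}.
\]

\begin{lemma}\label{lem:incr}
Let $(G,g)$ be $(u_a,\lambda_a)$, or $(H_{ab},\lambda_a\lambda_b)$ with
$a\ge b$. Then
\[
 [G]_{\gamma'}\le Cg\e_a,\qquad
 [G]_\gamma\le Cg\min(1,\lambda_n/\lambda_a)\e_a,\qquad
 [DG]_\gamma\le Cg\lambda_n\e_a .
\]
Consequently $[u_{\le b}]_{\gamma'}\le C\lambda_b$,
$[Du_{\le b}]_\gamma\le C\lambda_b\lambda_n$,
$[u_{\le b}]_\gamma\le C\min(\lambda_b,\lambda_n)$ and
$[u]_\gamma\le C\lambda_n$.
\end{lemma}

\begin{proof}
Any field $G=O_a(g;1)$ has increments at most $Cg\min(|z|,\ell_a)$, so
$[G]_\vartheta\le Cg\min(1,\ell_a/\ell_n)^{1-\vartheta}$. Since
$1-\gamma'=\alpha/4$ and $1-\gamma=\beta+\alpha/4$, this gives the first two
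bounds.

Next, $D_aG=O_a(g\lambda_a;1)$. For $u_a$ and $H_{aa}$ this is (V3). For $a>b$
it follows from (V3), \eqref{eq:H} and
\[
 D_aH_{ab}=D_au_a\cdot\nabla u_b+u_a\cdot\nabla D_au_b
 -(u_a\cdot\nabla u_{\le a})\cdot\nabla u_b .
\]
As $G=O_a(g;2)$, we also have $u_c\cdot\nabla G=O_c(g\lambda_c;1)$ for $c>a$.
Writing $DG=D_aG+\sum_{c>a}u_c\cdot\nabla G$, we obtain
\[
 [DG]_\gamma\le Cg\sum_{c\ge a}\min(\lambda_c,\lambda_n)\e_c
 \le Cg\lambda_n\e_a .
\]
The last assertions follow by summing over $a$.
\end{proof}

\section{An auxiliary observable and its gain}\label{sec:obs}

Fix $\varsigma\in\{0,\alpha/4\}$ and put $\rho=\beta/2+\varsigma\in(0,1/2)$.
The value $\varsigma=\alpha/4$ is needed only for
Theorem~\ref{thm:select}(b). Write $|k\wedge p|^2=|k|^2|p|^2-(k\cdot p)^2$.

\begin{lemma}[A superharmonic weight]\label{lem:weight}
There are smooth radial functions $\phi_i$ on $\R^d$, $i\ge0$, supported in the
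unit ball and uniformly bounded in $C^4$, such that
$m(k)=\sum_i2^{-2\rho i}\widehat\phi_i(2^{-i}k)$ satisfies
\begin{equation}\label{eq:m}
 m(k)\approx(1+|k|)^{-2\rho},\qquad1-m(k)\approx\min(1,|k|^2),
\end{equation}
and, for all $k\in\R^d$ and $r>0$,
\begin{equation}\label{eq:deficit}
 \avg_{|p|=r}|k\wedge p|^2\big(m(k)-m(k-p)\big)\approx
 \frac{r^2|k|^2}{(1+|k|)^{2\rho}}\min\Big(1,\frac{r^2}{(1+|k|)^2}\Big).
\end{equation}
\end{lemma}

\begin{proof}
We start in $\R^{d+2}$. Let $G$ be the Bessel kernel with
$\widehat G=(1+|k|^2)^{-1-\rho}$. It is positive and radial, and
$|\nabla^qG(Z)|\le C_q|Z|^{2\rho-d-q}$. Let $\chi=\chi_0*\chi_0$, where
$\chi_0\ge0$ is a nonzero smooth radial function supported in $\{|Z|\le1/4\}$.
Put $\Psi=c|Z|^{-2}\chi G$, with $c$ chosen so that $\int\Psi=1$, and let
$\widetilde m=\widehat\Psi$.

Since $\Psi$ is a compactly supported radial probability density,
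$1-\widetilde m\approx\min(1,|k|^2)$. Since $\widehat\chi\ge0$ is a nonzero
Schwartz function,
\[
 -\Delta\widetilde m=c'\,\widehat\chi*\widehat G\approx(1+|k|)^{-2-2\rho}.
\]
As $2+2\rho<d+2$, the average of this function over the ball $B(k,t)$ is
comparable to $(1+|k|+t)^{-2-2\rho}$. The mean value formula in $\R^{d+2}$
gives
\begin{align*}
 \widetilde m(k)-\avg_{|p|=r}\widetilde m(k-p)
 &=\int_0^r\frac t{d+2}\avg_{B(k,t)}(-\Delta\widetilde m)\dd t\\
 &\approx(1+|k|)^{-2\rho}\min\Big(1,\frac{r^2}{(1+|k|)^2}\Big).
\end{align*}
Since $\widetilde m$ vanishes at infinity, letting $r\to\infty$ shows that
$\widetilde m\approx(1+|k|)^{-2\rho}$.

A radial dyadic partition of unity gives
$\Psi(Z)=\sum_{i\ge0}2^{(d+2-2\rho)i}\Psi_i(2^iZ)$, with $\Psi_i$ smooth,
supported in the unit ball and uniformly bounded in $C^4$. Set
$\phi_i(z)=\int_{\R^2}\Psi_i(z,z')\dd z'$. Then $m(k)=\widetilde m(k,0)$, which
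proves \eqref{eq:m}.

For fixed $|k|$ and $|p|$, the value $m(k-p)$ depends only on the angle
$\varphi$ between $k$ and $p$. On a sphere in $\R^d$ this angle has density
proportional to $\sin^{d-2}\varphi$. The factor
$|k\wedge p|^2=r^2|k|^2\sin^2\varphi$ changes it to $\sin^d\varphi$, which is
the density on a sphere in $\R^{d+2}$. So \eqref{eq:deficit} follows from the
last display.
\end{proof}

Fix $N\ge N_0:=\max(j_0,3)$ and write $\ell=\ell_N$. For $n\ge N$ and
$b\ge j_0$ put
\[
 c_n=2^{-2\rho(n-N)},\qquad\Phi_n(z)=\ell_n^{-d}\phi_{n-N}(z/\ell_n),\qquad
 \Gamma^n_b(z)=2\big(C_b(0)-C_b(z)\big):\nabla^2\Phi_n(z).
\]
These functions are supported in $\{|z|\le\ell_n\}$, and we regard them as
functions on $\T^d$. Convolution with $\sum_nc_n\Phi_n$ is the Fourier
multiplier $m(\ell k)$.

\begin{lemma}[The gain]\label{lem:gain}
For $k\in2\pi\Z^d$,
\[
 \mathsf g(k):=-\sum_{n\ge N}c_n\sum_{b\ge j_0}\frac{\tau_b}2\,
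 \widehat\Gamma^n_b(k)\approx\kappa\lambda_N\,\omega_\varsigma(\ell|k|)^2 .
\]
\end{lemma}

\begin{proof}
The matrix $|p|^2\mathrm{Id}-p\otimes p$ annihilates $p$. Hence (V2) gives
\[
 \widehat\Gamma^n_b(k)=-\frac{2\sigma^2A_b^2}{(2\pi)^d}\int
 |\widehat\psi(p)|^2|k\wedge p|^2
 \big(\widehat\Phi_n(k)-\widehat\Phi_n(k-p/\ell_b)\big)\dd p .
\]
This is $O(A_b^2|k|^2)$, so the double series converges absolutely. Summation
in $n$ replaces $\widehat\Phi_n$ by $m(\ell\,\cdot)$. Put $r=\ell|k|$ and
$l=\ell/(1+r)\le\ell_{j_0}$. Since $\widehat\psi$ is radial and
$\tau_bA_b^2\approx\kappa\ell_b^{1+\alpha}$, \eqref{eq:deficit} yields
\[
 \mathsf g(k)\approx\frac{\kappa|k|^2}{(1+r)^{2\rho}}
 \sum_{b\ge j_0}\ell_b^{1+\alpha}\int|\widehat\psi(p)|^2|p|^2
 \min\big(1,|p|^2l^2/\ell_b^2\big)\dd p .
\]
The integral is comparable to $\min(1,l^2/\ell_b^2)$ because
$0\ne\psi\in H^2$. The sum is therefore comparable to $l^{1+\alpha}$. As
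$2\rho+1+\alpha=2+2\varsigma$, we get
$\mathsf g(k)\approx\kappa\lambda_Nr^2(1+r)^{-2-2\varsigma}$.
\end{proof}

\section{Commutator estimates for the two-point kernels}\label{sec:ker}

We identify a kernel $X(x,y)$ on $\T^d\times\T^d$ with its integral operator,
and write $\delta G=G(x)-G(y)$. A continuous kernel is \emph{cancelling at
scale $n$} if it is symmetric, vanishes for $\dist(x,y)>\ell_n$, and satisfies
$\int X(x,y)\dd y=0$ for all $x$. Let $\kn{X}_\vartheta$ be the least $L$ such
that
\begin{equation}\label{eq:kn}
 |X|\le L\ell_n^{-d},\qquad
 |X(x+z,y)-X(x,y)|\le L\ell_n^{-d}(|z|/\ell_n)^\vartheta
 \quad\text{for }|z|\le\ell_n .
\end{equation}
Note that $\kn X_\gamma\le\kn X_{\gamma'}$. The next lemma is an almost
orthogonality estimate of the standard Calder\'on--Zygmund type.

\begin{lemma}\label{lem:sum}
Let $a,b\ge0$ and $a+b<\vartheta<1$. If $X_n$ is cancelling at scale $n$ and
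$\kn{X_n}_\vartheta\le1$ for all $n\ge N$, then
\[
 \sum_{n\ge N}2^{-(a+b)(n-N)}|(f,X_ng)|
 \le C_{a,b,\vartheta}\,|f|_{a,\ell_N}|g|_{b,\ell_N} .
\]
\end{lemma}

\begin{proof}
Fix $n$, and abbreviate $X=X_n$ and $|f|=|f|_{0,\ell_n}$. Symmetry and
cancellation give
\begin{equation}\label{eq:incrform}
 (f,Xg)=-\frac12\iint X\,\delta f\,\delta g\dd x\dd y ,
\end{equation}
so $|(f,Xg)|\le C|f||g|$ by \eqref{eq:S2}. They also give
\[
 Xg(x+z)-Xg(x)=\int\big(X(x+z,y)-X(x,y)\big)\big(g(y)-g(x)\big)\dd y .
\]
For $|z|\le\ell_n$, the $L^2$ norm of this function of $x$ is at most
$C(|z|/\ell_n)^\vartheta|g|$. Thus
$|Xg|_{0,2^{-i}\ell_n}\le C2^{-\vartheta i}|g|$ for $i\ge0$.

Write $f=\sum_{i\ge0}f_i$, where $f_0$ contains the frequencies
$\ell_n|k|\le1$, and $f_i$, for $i\ge1$, those with
$2^{i-1}<\ell_n|k|\le2^i$. Decompose $g$ likewise. For $i\ge1$ we have
$|(f_i,Xg_j)|\le2|f_i|\,|Xg_j|_{0,2^{-i}\ell_n}$. Using the symmetry of $X$, we
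conclude that for all $i,j\ge0$
\[
 |(f_i,Xg_j)|\le C2^{-\vartheta\max(i,j)}|f_i||g_j| .
\]
Choose $a'>a$ and $b'>b$ with $a'+b'<\vartheta$. Summing in $i,j$ by the
Cauchy--Schwarz inequality gives
$|(f,X_ng)|\le C|f|_{a',\ell_n}|g|_{b',\ell_n}$. It remains to apply
Cauchy--Schwarz in $n$, together with
$\sum_{i\ge0}2^{-2ai}\omega_{a'}(2^{-i}r)^2\le C\omega_a(r)^2$ and the same
bound for $b,b'$.
\end{proof}

Fix $n\ge N$. Write $\Phi$ and $\Gamma_b$ for the kernels $\Phi_n(x-y)$ and
$\Gamma^n_b(x-y)$. Define
\[
 \B_a=u_a(x,t)\cdot\nabla_x+u_a(y,t)\cdot\nabla_y,\qquad
 \D=\partial_t+\sum_a\B_a,
\]
\[
 X_b=\B_b\Phi,\qquad Y_{bb}=\Big(\partial_t+\sum_{a\le b}\B_a\Big)X_b,\qquad
 Y_{ab}=\B_aX_b\quad(a>b).
\]
Thus $\D\Phi=\sum_bX_b$ and $\D X_b=\sum_{a\ge b}Y_{ab}$. The kernels $X_a$ and
$Y_{ab}$ are $C^1$ in $(t,x,y)$ on the closure of each window of scale $a$.

\begin{lemma}\label{lem:ker}
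Let $a\ge b$. Let $Y$ denote $Y_{ab}$ or, if $a=b$, either $Y_{bb}$ or
$\Gamma_b$. Then $X_b$, $Y$ and $\D Y$ are cancelling at scale $n$, and
\begin{gather*}
 \kn{X_b}_{\gamma'}\le C\lambda_b\e_b,\qquad
 \kn{X_b}_\gamma\le C\lambda_n\e_b,\\
 \kn Y_{\gamma'}\le C\lambda_a\lambda_b\e_a,\qquad
 \kn Y_\gamma\le C\lambda_n\lambda_b\e_a,\qquad
 \kn{\D Y}_\gamma\le C\lambda_n\lambda_a\lambda_b\e_a .
\end{gather*}
On the closure of a window $I$ of scale $a$,
\begin{equation}\label{eq:avg}
 \E_IX_a=0,\qquad\E_IY_{ab}=\mathbf 1_{\{a=b\}}\Gamma_b .
\end{equation}
\end{lemma}

\begin{proof}
We begin with \eqref{eq:avg}. The kernels $X_a$, and $Y_{ab}$ for $a>b$, are
linear in $u_a$, so they have mean zero by (V1) and (V2). Since $\E_I$ commutes
with $\partial_t$ and with $\B_c$ for $c<a$,
\[
 \E_IY_{aa}=\E_I\B_aX_a
 =\E_I\nabla^2\Phi[\delta u_a,\delta u_a]
 +\nabla\Phi\cdot\delta\dv\E_I(u_a\otimes u_a)=\Gamma_a .
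\]

The operators $\partial_t$ and $\B_c$ preserve symmetry and support. As
$\dv u_c=0$, they map a kernel whose integral in $y$ is independent of $(t,x)$
to a kernel whose integral in $y$ is zero. Together with \eqref{eq:avg}, this
shows that all the kernels are cancelling.

For $q\le3$, the product rule shows that
$\nabla^q\Phi[\delta G_1,\dots,\delta G_q]$ satisfies \eqref{eq:kn} with
$L=C\prod_i[G_i]_\vartheta$. Put $v=u_a$ if $a>b$, and $v=u_{\le b}$ if $a=b$.
Since $\D(x-y)=\delta u$ and $\D\,\delta G=\delta DG$,
\begin{align*}
 X_b&=\nabla\Phi\cdot\delta u_b,\qquad
 Y_{ab}=\nabla^2\Phi[\delta v,\delta u_b]+\nabla\Phi\cdot\delta H_{ab},\\
 \D Y_{ab}&=\nabla^3\Phi[\delta u,\delta v,\delta u_b]
 +\nabla^2\Phi[\delta Dv,\delta u_b]+\nabla^2\Phi[\delta v,\delta Du_b]\\
 &\quad+\nabla^2\Phi[\delta u,\delta H_{ab}]+\nabla\Phi\cdot\delta DH_{ab}.
\end{align*}
Lemma~\ref{lem:incr} now gives the bounds for these three kernels. In the terms
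containing $v$, the factor $\e_a$ comes from $v$ if $a>b$ and from $u_b$ if
$a=b$.

The first two bounds for $\Gamma_b$ follow by averaging those for $Y_{bb}$. For
the third, $\D\Gamma_b=\delta u\cdot\nabla_z\Gamma^n_b$. By (V2),
$\nabla C_b=O_b(\lambda_b^2;1)$ and $\nabla C_b(0)=0$. Hence
$[\nabla C_b]_\gamma\le C\lambda_b^2\e_b$, and for $|z|\le2\ell_n$
\[
 |C_b(0)-C_b(z)|+\ell_n|\nabla C_b(z)|\le C\lambda_b^2\e_b\ell_n^2 .
\]
So $\ell_n\nabla_z\Gamma^n_b$ satisfies \eqref{eq:kn} with $\vartheta=\gamma$
and $L=C\lambda_b^2\e_b$. The factor $\delta u/\ell_n$ costs
$C[u]_\gamma\le C\lambda_n$.
\end{proof}

\section{The corrected observable and the balance law}\label{sec:corr}

\begin{proposition}[Balance law]\label{prop:balance}
There is $\kappa_0>0$ with the following property. Let $\kappa\le\kappa_0$,
$\varsigma\in\{0,\alpha/4\}$, $N\ge N_0$ and $\ell=\ell_N$. There are random
bounded symmetric operators $Q(t)$ and $\G(t)$ such that, for all $t$, all
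realizations and all $f,g\in L^2_0$,
\begin{gather}
 (f,Qf)\approx\sum_k(1+\ell|k|)^{-2\rho}|\widehat f(k)|^2,\qquad
 \|f\|^2-(f,Qf)\approx|f|_{0,\ell}^2,\label{eq:Q}\\
 (f,\G f)\approx\kappa\ell^{-\beta}|f|^2_{\varsigma,\ell},\qquad
 |(g,Qf)|\le C\ell^{-2\rho}\|g\|_{-\beta-\varsigma}\|f\|_{-\varsigma}.
 \label{eq:G}
\end{gather}
Every causal solution $w$ of \eqref{eq:tr} satisfies, for $s\le t$,
\begin{equation}\label{eq:balance}
 \E(w,Qw)(t)+\int_s^t\E(w,\G w)=\E(w,Qw)(s)+2\int_s^t\E(F,Qw).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the correctors.} Let $h_b(t)\in(0,\tau_b]$ be the time left in
the current window of scale $b$. For $a\ge b$, nesting gives $h_a\le h_b$. Put
\[
 q_{ab}=h_ah_b-\tfrac12h_a^2,\qquad
 \widetilde q_b=\tfrac12h_b(h_b-\tau_b),\qquad
 \widetilde Y_{ab}=Y_{ab}-\mathbf 1_{\{a=b\}}\Gamma_b .
\]
The weights $h_b$ and $q_{ab}$ are those of \cite[Section 5]{FM}. The
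additional weight $\widetilde q_b$ spreads the gain of a window evenly over
that window. Inside windows,
\begin{equation}\label{eq:weights}
 \partial_th_b=-1,\qquad\partial_tq_{ab}=-h_b,\qquad
 \partial_t\widetilde q_b=\tfrac12\tau_b-h_b .
\end{equation}
Both $h_a$ and $q_{ab}$ tend to zero at the end of each window of scale $a$,
and $\widetilde q_b$ is continuous on $\R$. Also $0\le q_{ab}\le\tau_a\tau_b$
and $|\widetilde q_b|\le\tau_b^2$.

Let $K=\lceil(2/\beta)\log_2(1/\kappa)\rceil$, so that
$2^{-\beta K}\le\kappa^2$. Using the kernels built from $\Phi_n$, and always
with $b\ge j_0$, define
\begin{align*}
 Z_n&=\sum_{b\ge n-K}\Big(h_bX_b+\sum_{a\ge b}q_{ab}\widetilde Y_{ab}
 +\widetilde q_b\Gamma_b\Big),\qquad
 \Gamma^n=\sum_b\frac{\tau_b}2\Gamma_b,\\
 E_n&=\sum_{b<n-K}\Big(X_b-\frac{\tau_b}2\Gamma_b\Big)
 +\sum_{b\ge n-K}\Big(\sum_{a\ge b}q_{ab}\D\widetilde Y_{ab}
 +\widetilde q_b\D\Gamma_b\Big).
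\end{align*}
By \eqref{eq:weights}, termwise differentiation gives
\begin{equation}\label{eq:alg}
 \D(\Phi_n+Z_n)=\Gamma^n+E_n .
\end{equation}
For fixed $n$, Lemma~\ref{lem:ker} bounds every series in this computation, in
the supremum norm, by a convergent deterministic series. We have
$\sum_{b\ge n-K}\e_b\le CK$, $\sum_{a\ge b\ge n-K}\e_a\le CK^2$ and
$\sum_{b<n-K}\lambda_b\le C\kappa^2\lambda_n$. So if $\kappa K\le1$,
Lemma~\ref{lem:ker} and \eqref{eq:tau} give
\begin{equation}\label{eq:ZE}
 \kn{Z_n}_{\gamma'}\le C\kappa K,\qquad
 \kn{E_n}_\gamma\le C\kappa^2K^2\lambda_n,\qquad
 \kn{\Gamma^n}_\gamma\le C\kappa\lambda_n .
\end{equation}

\emph{Step 2: summation over $n$.} Set
\[
 Q=\sum_{n\ge N}c_n(\Phi_n+Z_n),\qquad\G=-\sum_{n\ge N}c_n(\Gamma^n+E_n).
\]
Note that $2\rho<\gamma'$, $2\varsigma<\gamma$ and
$c_n\lambda_n=\lambda_N2^{-2\varsigma(n-N)}$. Lemma~\ref{lem:sum} and
\eqref{eq:ZE} give
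\begin{align*}
 \sum_nc_n|(g,Z_nf)|&\le C\kappa K\min\big(|g|_{\rho,\ell}|f|_{\rho,\ell},\
 |g|_{\beta+\varsigma,\ell}|f|_{\varsigma,\ell}\big),\\
 \sum_nc_n|(g,E_nf)|&\le C\kappa^2K^2\lambda_N
 |g|_{\varsigma,\ell}|f|_{\varsigma,\ell}.
\end{align*}
The second bound also holds for $\Gamma^n$, with $\kappa$ in place of
$\kappa^2K^2$. Thus the series converge absolutely as bilinear forms on $L^2$.
The main parts of $Q$ and $\G$ are the multipliers $m(\ell k)$ and
$\mathsf g(k)$. By \eqref{eq:m}, $\omega_\rho(|k|)^2\le C\min(m(k),1-m(k))$.
Choose $\kappa_0$ so that $\kappa K^2$ is sufficiently small for all
$\kappa\le\kappa_0$. Then \eqref{eq:Q} and \eqref{eq:G} follow from
\eqref{eq:m}, Lemma~\ref{lem:gain} and $|f|_{a,\ell}\le\ell^{-a}\|f\|_{-a}$.

\emph{Step 3: the identity.} If $X$ is symmetric and $C^1$ on
$[t_1,t_2]\times\T^d\times\T^d$, then along almost every path
\[
 (w,Xw)\Big|_{t_1}^{t_2}=\int_{t_1}^{t_2}(w,\D X\,w)+2(F,Xw).
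\]
This follows from \eqref{eq:tr} when $X$ is a trigonometric polynomial in
$(x,y)$, and in general by approximation in $C^1$. Apply it, window by window,
to $\Phi_n$ and to each single term of $Z_n$.

Each term has finitely many jumps in $(s,t]$. They occur at the left endpoints
$\zeta$ of windows $I$ of some scale $a$, and equal
\[
 \tau_a\big(w(\zeta),X_a(\zeta)w(\zeta)\big)\qquad\text{or}\qquad
 q_{ab}(\zeta)\big(w(\zeta),\widetilde Y_{ab}(\zeta)w(\zeta)\big).
\]
By (V1), the kernels here depend only on windows that start at or before
$\zeta$. The data of $I$ are independent of the $\sigma$-field generated by
$\F_\zeta$ and the data of the other windows starting at $\zeta$. Since
$w(\zeta)$ is $\F_\zeta$-measurable, \eqref{eq:avg} shows that every jump has
mean zero. This is the only place where adaptedness enters.

Now take expectations, sum over $a$ and $b$ using \eqref{eq:alg}, multiply by
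$c_n$, and sum over $n$. Steps 1 and 2 justify these summations by dominated
convergence. The result is \eqref{eq:balance}.
\end{proof}

From now on $\kappa\le\kappa_0$ is fixed.

\begin{corollary}[Stability]\label{cor:stab}
Let $\varsigma\in\{0,\alpha/4\}$. Every mean-zero causal solution satisfies
\[
 \E\|w(t)\|^2_{-\beta/2-\varsigma}+\int_s^t\E\|w\|^2_{-\varsigma}
 \le C\,\E\|w(s)\|^2_{-\beta/2-\varsigma}
 +C\int_s^t\E\|F\|^2_{-\beta-\varsigma}.
\]
\end{corollary}

\begin{proof}
Take $N=N_0$ in \eqref{eq:balance}. By \eqref{eq:G},
$2|(F,Qw)|\le\frac12(w,\G w)+C\|F\|^2_{-\beta-\varsigma}$. Now use
\eqref{eq:Q} and \eqref{eq:G}.
\end{proof}

\section{Selection of the causal solution}\label{sec:select}

We recall the standard properties of \eqref{eq:ad} for a bounded
divergence-free drift; see \cite[Section 8]{FM}. The operators $U^\mu(t,s)$
preserve positivity, constants and integrals, so they contract every $L^p$.
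The energy identity gives
$2\mu\int_s^\infty\|\nabla\theta^\mu\|^2\le\|\theta^\mu(s)\|^2$. The adjoint
is $U^\mu(t,s)^*=\overline U{}^\mu(-s,-t)$, where the bar refers to
$\overline u$.

Pairing $\theta=U^\mu(\cdot,s)f$ with $\varphi=U^{\mu'}(t,\cdot)^*g$ shows that
$((U^\mu-U^{\mu'})(t,s)f,g)=(\mu'-\mu)\int_s^t(\nabla\theta,\nabla\varphi)$.
Hence
\begin{equation}\label{eq:mumu}
 \|U^\mu(t,s)-U^{\mu'}(t,s)\|_{L^2\to L^2}
 \le\frac{|\mu-\mu'|}{2\sqrt{\mu\mu'}} .
\end{equation}
For smooth $f$ and $\mu\le1$, Duhamel's formula gives
\begin{equation}\label{eq:lip}
 \|U^\mu(t,s)f-f\|+\|U^\mu(t,s)^*f-f\|\le C(t-s)\|f\|_{C^2}.
\end{equation}
So $s\mapsto U^\mu(t,s)f$ and $t\mapsto U^\mu(t,s)^*f$ are Lipschitz,
uniformly in $\mu$.

Fix a smooth radial probability density $\chi$ on $\R^d$, supported in the
unit ball, with $\widehat\chi\ge0$. Let $\M_\ell$ be convolution with
$\chi_\ell=\ell^{-d}\chi(\cdot/\ell)$. The commutator $[u\cdot\nabla,\M_\ell]$
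has the symmetric kernel $\nabla\chi_\ell(x-y)\cdot\delta u$, with zero
marginals. By \eqref{eq:incrform} and the H\"older bound on $u$, we get a form
of the Constantin--E--Titi estimate \cite{CET}:
\begin{equation}\label{eq:cet}
 |([u\cdot\nabla,\M_\ell]f,g)|\le C\ell^{-\beta}|f|_{0,\ell}|g|_{0,\ell},\qquad
 \|[u\cdot\nabla,\M_\ell]f\|_{-a}\le C\ell^{a-\beta}|f|_{0,\ell},
\end{equation}
for $0\le a\le1$. The second bound follows from the first by duality.

\begin{lemma}\label{lem:cauchy}
Let $\theta_0\in L^2(\Omega;L^2_0)$ be $\F_s$-measurable and
$\theta^\mu=U^\mu(\cdot,s)\theta_0$. For $0<\mu'\le\mu\le1$,
\begin{gather}
 \sup_{t\ge s}\E\|\theta^\mu-\theta^{\mu'}\|^2_{-\beta/2}
 +\int_s^\infty\E\|\theta^\mu-\theta^{\mu'}\|^2
 \le C\ell(\mu)^\beta\,\E\|\theta_0\|^2,\label{eq:cauchy}\\
 \int_s^\infty\E\|\theta^\mu\|^2
 \le C\,\E\|\theta_0\|^2_{-\beta/2}+C\ell(\mu)^\beta\,\E\|\theta_0\|^2 .
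 \label{eq:green}
\end{gather}
\end{lemma}

\begin{proof}
Let $\ell=\ell(\mu)$, so that $\ell^2/\mu=\ell^\beta$. The process
$\M_\ell\theta^\mu$ is a causal solution with force
$F=[u\cdot\nabla,\M_\ell]\theta^\mu+\mu\Delta\M_\ell\theta^\mu$. By
\eqref{eq:cet} and \eqref{eq:S2},
\[
 \|F\|_{-\beta}+\|\theta^\mu-\M_\ell\theta^\mu\|
 \le C(\ell+\mu\ell^{-\alpha})\|\nabla\theta^\mu\|
 \le C\ell\|\nabla\theta^\mu\| .
\]
The square of the right side has time integral at most
$C\ell^\beta\|\theta_0\|^2$. Also
$\|\theta^\mu-\M_\ell\theta^\mu\|^2_{-\beta/2}\le C\ell^\beta\|\theta_0\|^2$ at
every time $t\ge s$. Apply Corollary~\ref{cor:stab} with $\varsigma=0$, first
to $\M_{\ell(\mu)}\theta^\mu-\M_{\ell(\mu')}\theta^{\mu'}$ and then to
$\M_{\ell(\mu)}\theta^\mu$.
\end{proof}

\begin{proposition}\label{prop:weak}
Almost surely, $U^\mu(t,s)$ converges as $\mu\downarrow0$ to an operator
$U(t,s)$ in the weak operator topology, locally uniformly in $s\le t$. For
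rational $s$ and all $f\in L^2_0$ in a fixed countable dense set of smooth
functions, $U^\mu(\cdot,s)f\to U(\cdot,s)f$ in $L^2((s,\infty)\times\T^d)$.
Estimate \eqref{eq:cauchy} holds with $\mu'=0$, and \eqref{eq:green} with
$\mu=0$.
\end{proposition}

\begin{proof}
Define $\mu_i$ by $\ell(\mu_i)^{\beta/2}=i^{-2}$. Let $f$ be in the countable
set and let $s\le t$ be rational. By \eqref{eq:cauchy}, the series
\[
 \sum_i\Big(\|\theta^{\mu_i}(t)-\theta^{\mu_{i+1}}(t)\|_{-\beta/2}
 +\|\theta^{\mu_i}-\theta^{\mu_{i+1}}\|_{L^2((s,\infty)\times\T^d)}\Big)
\]
has finite mean. So $\theta^{\mu_i}$ converges almost surely in both norms.
Since $\mu_{i+1}/\mu_i\to1$, \eqref{eq:mumu} extends the convergence to
$\mu\downarrow0$. For smooth $f,g$, the functions
$(s,t)\mapsto(U^\mu(t,s)f,g)$ are uniformly Lipschitz by \eqref{eq:lip}. As the
$U^\mu$ are contractions, the weak operator convergence follows. The last
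assertion is Fatou's lemma.
\end{proof}

The limit $U(t,s)$ is $\F_t$-measurable and preserves positivity, constants and
integrals. It satisfies $U(t,s)^*=\overline U(-s,-t)$, and $U(\cdot,s)f$ is a
weakly continuous solution of \eqref{eq:tr} with $F=0$ for every $f$ and $s$.

\begin{proof}[Proof of Theorem~\ref{thm:select}(a),(b)]
The process $\theta$ is a causal solution. The difference of two causal
solutions has zero initial value, hence zero mean, and it vanishes by
Corollary~\ref{cor:stab}. This proves (a).

For (b), let $F_n=\partial_t\theta_n+\dv(u\theta_n)$ and
$\varsigma=\alpha/4$. The process $\M_\ell\theta_n-\theta$ is a causal solution
with force $[u\cdot\nabla,\M_\ell]\theta_n+\M_\ell F_n$. By \eqref{eq:cet}, the
$\|\cdot\|_{-\beta-\varsigma}$ norm of this force is at most
$C\ell^\varsigma\|\theta_n\|+C_{\ell,m}\|F_n\|_{H^{-m}}$. Also
$\|f-\M_\ell f\|_{-\beta/2-\varsigma}\le C\ell^\varsigma\|f\|$ for $\ell\le1$.
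Corollary~\ref{cor:stab} gives
\[
 \limsup_n\ \sup_t\E\|\theta_n(t)-\theta(t)\|^2_{-\beta/2-\varsigma}
 \le C(1+T-s)\,\ell^{2\varsigma}\sup_{n,t}\E\|\theta_n(t)\|^2 .
\]
Let $\ell\downarrow0$.
\end{proof}

Uniqueness from time $r$ implies that, for deterministic $s\le r\le t$,
\begin{equation}\label{eq:cocycle}
 U(t,s)=U(t,r)U(r,s)\qquad\text{almost surely.}
\end{equation}

\section{Dissipation and the structure function}\label{sec:OC}

The following local form of the Obukhov--Corrsin law drives the almost sure
statements.

\begin{proposition}\label{prop:local}
Let $f\in L^2(\Omega;L^2_0)$ be $\F_r$-measurable, and put
$\mathbf D_h=\|f\|^2-\|U(r+h,r)f\|^2$. Almost surely,
\begin{align}
 0\le\mathbf D_h&\le CS_2(f;h^{1/\beta})&&(h>0),\label{eq:up}\\
 \E[\mathbf D_h\mid\F_r]&\ge cS_2(f;h^{1/\beta})&&(0<h\le1).\label{eq:low}
\end{align}
Consequently, with a smaller $c$,
\begin{equation}\label{eq:prob}
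 \PP\big(\mathbf D_h\ge cS_2(f;h^{1/\beta})\mid\F_r\big)\ge c
 \qquad(0<h\le1).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Upper bound.} Put $\ell=h^{1/\beta}$ and $U=U(r+h,r)$. Let $\Psi$ be the
flow map of $\M_\ell u$ from time $r$ to $r+h$. We have
$|u-\M_\ell u|\le C\ell/h$ and $|\nabla\M_\ell u|\le C/h$. By Gronwall's
inequality, $\Psi^{\pm1}$ are $C$-Lipschitz, and the solution of \eqref{eq:sde}
with $X_r=x$ satisfies
\[
 \dist(X_{r+h},\Psi(x))\le C\ell+C\sqrt\mu\sup_{r\le t\le r+h}|B_t-B_r| .
\]
By Proposition~\ref{prop:weak}, the measures $\p^\mu(r,x;r+h,y)\dd x\dd y$
converge weakly to a measure $\pi$ with Lebesgue marginals, such that
$\int f(x)g(y)\dd\pi=(Uf,g)$ for $f,g\in L^2$. Moreover
\begin{equation}\label{eq:support}
 \dist(y,\Psi(x))\le Ch^{1/\beta}\qquad\text{on the support of }\pi .
\end{equation}
For any $g\in L^2$,
\[
 \int|f(x)-g(y)|^2\dd\pi=\mathbf D_h+\|g-Uf\|^2\ge\mathbf D_h .
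\]
Take $g=(\M_\ell f)\circ\Psi^{-1}$. On the support of $\pi$ we have
$\dist(x,\Psi^{-1}y)\le C\ell$, and therefore
$|f(x)-g(y)|^2\le C\avg_{|z|\le C\ell}|f(x+z)-f(x)|^2$. Integration and
\eqref{eq:S2} give \eqref{eq:up}.

\emph{Lower bound.} We may replace $f$ by $\mathbf 1_Af$ with $A\in\F_r$, so it
suffices to prove \eqref{eq:low} in expectation. Use
Proposition~\ref{prop:balance} with $\varsigma=0$, with a length $\ell=\ell_N$
to be chosen, and with $\theta=U(\cdot,r)f$. Put
\[
 y(t)=\E\big[\|\theta\|^2-(\theta,Q\theta)\big](r+t)
 \approx\E S_2(\theta(r+t);\ell),\qquad\mathsf d(t)=\E\mathbf D_t .
\]
The function $y$ is bounded, and $\mathsf d$ is nondecreasing by
\eqref{eq:cocycle}. By \eqref{eq:Q}--\eqref{eq:balance} there is a constant
$C_0$ such that, with $\tau=C_0\ell^\beta$,
\[
 y(t)\ge y(0)-\mathsf d(t)+\frac1\tau\int_0^ty .
\]
Integrate against $\tau^{-1}e^{-t/\tau}\dd t$ over $(0,\infty)$. The left side
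and the last term have the same integral, so
\[
 y(0)\le\int_0^\infty e^{-L}\,\mathsf d(L\tau)\dd L .
\]
By \eqref{eq:up} and \eqref{eq:S2},
$\mathsf d(L\tau)\le C(1+L)^{2/\beta}y(0)$. Hence, for a large constant $L_0$,
the range $L>L_0$ contributes at most $y(0)/2$. It follows that
$y(0)\le2\,\mathsf d(L_0\tau)$. Given $h\le1$, choose the least $N\ge N_0$ with
$L_0C_0\ell_N^\beta\le h$. Then $\ell_N\approx h^{1/\beta}$, and \eqref{eq:low}
follows.

Finally, a random variable with values in $[0,C]$ and mean at least $c$ is at
least $c/2$ with probability at least $c/(2C)$. This gives \eqref{eq:prob}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:OC}]
The upper bound in \eqref{eq:rate} is \eqref{eq:cauchy} with $\mu'=0$. Denote
the integral in \eqref{eq:OC} by $\Sigma_\mu(\ell)^2$.

The function $\E\|\theta^0(t)\|^2$ is nonincreasing and, by \eqref{eq:green},
integrable. So it tends to zero. Let $t\to\infty$ in \eqref{eq:balance} with
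$\varsigma=0$ and $F=0$. This gives
\[
 \Sigma_0(\ell)^2\approx\ell^\beta\sum_k(1+\ell|k|)^{-\beta}
 |\widehat\theta_0(k)|^2
\]
for $\ell=\ell_N$, and then for all $\ell\le1$ by \eqref{eq:S2}. This proves
\eqref{eq:OC} for $\mu=0$.

For $\mu>0$, the triangle inequality and the energy identity give
\[
 |\Sigma_\mu(\ell)-\Sigma_0(\ell)|^2
 \le4\int_0^\infty\E\|\theta^\mu-\theta^0\|^2\le C\ell(\mu)^\beta,\qquad
 \Sigma_\mu(\ell)^2\le\frac{\ell^2}{\mu}.
\]
The first estimate proves the upper bound in \eqref{eq:OC} for
$\ell\ge\ell(\mu)$, and the lower bound. The second proves the upper bound for
$\ell\le\ell(\mu)$. If $\ell(\mu)\le\ell_*$ and $\ell=\varepsilon\ell(\mu)$
with $\varepsilon\le1$, then
\[
 \Sigma_0(\ell)-\Sigma_\mu(\ell)
 \ge(c\varepsilon^{\beta/2}-\varepsilon)\,\ell(\mu)^{\beta/2}.
\]
A small fixed $\varepsilon$ gives the lower bound in \eqref{eq:rate}.
\end{proof}

\section{Continuity in time and strong convergence}\label{sec:cont}

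We must exclude random times at which a positive amount of variance sits at
arbitrarily small scales. Proposition~\ref{prop:local} shows that such variance
would, with positive probability, be lost in two separate portions within a
very short time. A bounded monotone function cannot do this on arbitrarily
short intervals.

\begin{lemma}\label{lem:cont}
Let $f\in L^2_0$ be deterministic and let $s$ be rational. Almost surely,
$\theta=U(\cdot,s)f$ is continuous from $[s,\infty)$ to $L^2$.
\end{lemma}

\begin{proof}
Assume $\|f\|=1$. Put $\En(t)=\|\theta(t)\|^2$ and, for dyadic $h\le1$,
\[
 \varrho_h(t)=\En(t)-\big(\theta(t),\M_{h^{1/\beta}}\theta(t)\big)
 \approx S_2(\theta(t);h^{1/\beta}).
\]
The time derivative of $(\theta,\M_\ell\theta)$ is
$([u\cdot\nabla,\M_\ell]\theta,\theta)$. So by \eqref{eq:cet} the function
$\En-\varrho_h$ is Lipschitz with constant $C/h$.

By \eqref{eq:cocycle} and \eqref{eq:up}, the restriction of $\En$ to the
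rationals is almost surely nonincreasing and right-continuous. Hence there is a
finite random measure $\mathfrak m$ with
$\En(t_1)-\En(t_2)=\mathfrak m((t_1,t_2])$ for rational $s\le t_1<t_2$.

Fix $\varepsilon_1\in(0,1)$, and let $\varepsilon_2\in(0,\varepsilon_1)$ be
chosen below. Fix $h$ and a finite set of rational times. Let $T$ be the first
of them at which $\varrho_h>\varepsilon_1$, with $T=\infty$ if there is none.
On $\{T<\infty\}$, let $h'$ be the largest of $h/2,h/4,\dots$ such that
$\varrho_{h'}(T)\le\varepsilon_2$. It exists because $\theta(T)\in L^2$. Since
$\varrho_{2h'}(T)>\varepsilon_2$, \eqref{eq:S2} gives
\[
 \varrho_{h'}(T)\ge c\varepsilon_2,\qquad
 \varepsilon_1<\varrho_h(T)\le C(h/h')^{2/\beta}\varepsilon_2 .
\]
By \eqref{eq:up} and the Lipschitz bound,
\[
 \varrho_h(T+h')\ge\varepsilon_1-C\varepsilon_2-Ch'/h
 \ge\varepsilon_1-C\varepsilon_2-C(\varepsilon_2/\varepsilon_1)^{\beta/2}.
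\]
Choose $\varepsilon_2$, independently of $h$, so that the right side is at
least $\varepsilon_1/2$.

The pair $(T,h')$ takes countably many values, and each event
$\{T=t,\ h'=h_1\}$ lies in $\F_t$. Apply \eqref{eq:prob} at time $T$ with step
$h'$, and then at time $T+h'$ with step $h$. With probability at least
$c^2\PP(T<\infty)$, both $(T,T+h']$ and $(T+h',T+h'+h]$ have
$\mathfrak m$-measure at least $\varepsilon_3:=c'\varepsilon_2$.

Let $\Omega_h$ be the event that some two adjacent disjoint intervals, with
rational endpoints and lengths at most $h$, both have measure at least
$\varepsilon_3$. Letting the finite set of times increase, we obtain
\[
 \PP\Big(\sup_{t\in\mathbb Q,\ t\ge s}\varrho_h(t)>\varepsilon_1\Big)
 \le c^{-2}\,\PP(\Omega_h).
\]
The events $\Omega_h$ decrease as $h\downarrow0$, and their intersection is
null. Indeed, on the intersection a sequence of such pairs of intervals would
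shrink to a point $t_*$, which is finite because $\mathfrak m$ is finite. One
interval of each pair misses $t_*$, and its measure tends to zero.

The function $\varrho_h$ is lower semicontinuous, so its supremum over the
rationals equals its supremum over $[s,\infty)$. Since $0\le\widehat\chi\le1$,
we have $\|\theta-\M_{h^{1/\beta}}\theta\|^2\le\varrho_h$. Thus the continuous
paths $\M_{h^{1/\beta}}\theta$ converge to $\theta$ uniformly, in probability,
and hence almost surely along a subsequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}(a)]
Let $s$ be rational and let $f$ be in the countable set of
Proposition~\ref{prop:weak}. Write $\theta^\mu=U^\mu(\cdot,s)f$ and
$\theta=\theta^0$. Almost surely, the nonincreasing functions
$\|\theta^\mu(t)\|$ converge in $L^2(s,\infty)$ to the continuous function
$\|\theta(t)\|$. The latter is then nonincreasing and tends to zero, and all
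these functions agree at $t=s$. So the convergence is uniform on $[s,\infty)$.
Now
\[
 \|\theta^\mu-\theta\|^2=\|\theta^\mu\|^2-\|\theta\|^2
 -2(\theta^\mu-\theta,\theta).
\]
The last term tends to zero locally uniformly, because the weak convergence is
locally uniform and $\theta$ is continuous. It is uniformly small for large
$t$. This proves (a) for these $s$ and $f$. Approximating a real $s$ from below
by rationals, \eqref{eq:lip} extends it to all $s$. Contraction extends it to
all data.
\end{proof}

Consequently \eqref{eq:cocycle} holds for all times on one event of full
probability. Applying the result to $\overline u$ shows that the adjoints
$U^\mu(t,s)^*$ also converge strongly, for all $s\le t$.

\section{Transition densities and Richardson dispersion}\label{sec:dens}

Let $\|\cdot\|_\HS$ be the Hilbert--Schmidt norm on $L^2_0$. Thus
$\|U^\mu(t,s)\|_\HS$ is the $L^2(\T^d\times\T^d)$ norm of $\p^\mu-1$.

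\begin{lemma}[Nash estimate]\label{lem:nash}
For $s<t$ and $0\le\mu\le1$, we have
$\E\|U^\mu(t,s)\|_\HS^2\le C(t-s)^{-d/\beta}$.
\end{lemma}

\begin{proof}
Let $f\in L^2_0$ be deterministic with $\|f\|_{L^1}\le2$. Put
$\theta(t)=U^\mu(s+t,s)f$ and $y(t)=\E\|\theta(t)\|^2$. It suffices to show
that $y(t)\le Ct^{-d/\beta}$. Indeed, taking $f=\chi_\ell(\cdot-x)-1$ and
integrating in $x$ then bounds $\E\|U^\mu\M_\ell\|_\HS^2$, and Fatou's lemma
allows $\ell\downarrow0$.

We have $\|\theta(t)\|_{L^1}\le2$ for all $t$. Put $t_\mu=\ell(\mu)^\beta$. If
$\mu>0$, the energy identity and Nash's inequality
$\|\theta\|^{2+4/d}\le C\|\nabla\theta\|^2\|\theta\|_{L^1}^{4/d}$ give
\begin{equation}\label{eq:nash0}
 \|\theta(t)\|^2\le C(\mu t)^{-d/2}.
\end{equation}
This proves the claim for $t\le4t_\mu$. It also shows that
$t_\mu\,y(t)^{\beta/d}\le C$ for $t\ge t_\mu$, a bound that is trivial if
$\mu=0$.

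Since $|\widehat\theta(k)|\le2$, splitting the frequencies at $|k|=L$ gives
$\E\|\theta\|^2_{-\beta/2}\le CL^{d-\beta}+L^{-\beta}y$. Take $L=y^{1/d}$, and
apply \eqref{eq:green} from time $s+t$. We obtain
\[
 I(t):=\int_t^\infty y\le Cy(t)^{1-\beta/d}\qquad(t\ge t_\mu).
\]
Thus $I'\le-cI^{d/(d-\beta)}$ almost everywhere, and
$I(t)\le C(t-t_\mu)^{1-d/\beta}$. As $y$ is nonincreasing,
$y(t)\le2I(t/2)/t\le Ct^{-d/\beta}$ for $t\ge4t_\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}(b)]
Fix $r\in\R$ and $h>0$, and let $(s,t)$ range over the square
$\mathcal R=(r-2h,r-h)\times(r+h,r+2h)$. For $\mu,\mu'\in[0,1]$,
\begin{equation}\label{eq:split}
\begin{aligned}
 (U^\mu-U^{\mu'})(t,s)={}&(U^\mu-U^{\mu'})(t,r)\,U^\mu(r,s)\\
 &+U^{\mu'}(t,r)\,(U^\mu-U^{\mu'})(r,s).
\end{aligned}
\end{equation}
Put $z(\mu)=\|(U^\mu-U)(t,s)\|_\HS$, and take $\mu'=0$. The operator
$U^\mu(r,s)$ is $\F_r$-measurable. So we may apply \eqref{eq:cauchy} from time
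$r$ to the images under $U^\mu(r,s)$ of an orthonormal basis, and sum using
Lemma~\ref{lem:nash}. This bounds the first term of \eqref{eq:split},
integrated in $t$. The adjoint of the second term has the same form for the
reversed field, and is bounded after integration in $s$. Hence
\[
 \iint_{\mathcal R}\E z(\mu)^2\dd s\dd t\le C_h\,\ell(\mu)^\beta .
\]

By \eqref{eq:nash0}, the Hilbert--Schmidt norms are locally bounded in $\mu>0$.
So \eqref{eq:split} and \eqref{eq:mumu} show that, on any time interval,
$\mu\mapsto U^\mu$ is locally Lipschitz on $(0,1]$ in the Hilbert--Schmidt
norm. They also give
\[
 \mu|z'(\mu)|\le\|U^\mu(r,s)\|_\HS+\|U^\mu(t,r)\|_\HS
\]
for almost every $\mu$. By Lemma~\ref{lem:nash} and Cauchy--Schwarz, for
$\mu_0\le1$,
\begin{equation}\label{eq:sob}
 \E\iint_{\mathcal R}\int_0^{\mu_0}\Big(\frac{z^2}\mu+|(z^2)'|\Big)
 \dd\mu\dd s\dd t\le C_h\,\ell(\mu_0)^{\beta/2}.
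\end{equation}
When the inner integral is finite, $z^2$ has a limit as $\mu\downarrow0$, and
the limit is zero.

Let $r$ and $h$ run over the rationals. Almost surely, every interval $(s,t)$
contains an interval $(s',t')$ such that $U^\mu(t',s')\to U(t',s')$ in the
Hilbert--Schmidt norm. Write
$U^\mu(t,s)=U^\mu(t,t')\,U^\mu(t',s')\,U^\mu(s',s)$. The outer factors are
contractions that converge strongly together with their adjoints. So the
product converges in the Hilbert--Schmidt norm.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rich}]
Since $u$ is bounded, the laws of \eqref{eq:sde} for $x\in\T^d$ and $\mu\le1$
lie in a compact set of probability measures on $C([s,\infty);\T^d)$. For
continuous $\varphi_i$ and $s\le t_1<\dots<t_n$, the expectation of
$\prod_i\varphi_i(X_{t_i})$, as a function of $x$, is
\[
 U^\mu(t_1,s)^*\Big(\varphi_1\,U^\mu(t_2,t_1)^*\big(\varphi_2\cdots
 U^\mu(t_n,t_{n-1})^*\varphi_n\big)\Big).
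\]
It converges in $L^2$ to the same expression with $U$. Countably many such
expectations determine the topology of the compact set. This proves the
convergence in measure and identifies the limit. The limit is carried by
solutions of $\dot X=u(X,t)$ because $u$ is bounded and continuous in $x$.

The upper bound on $V$ follows from \eqref{eq:support}. Two independent points
with density $g$ lie within distance $l$ of each other with probability at most
$Cl^d\|g\|^2$. So their mean square distance is at least $c\|g\|^{-4/d}$. By
Jensen's inequality in $x$,
\[
 V(s,t)\ge c\big(1+\|U(t,s)\|_\HS^2\big)^{-2/d}.
\]
Lemma~\ref{lem:nash} and Markov's inequality complete the proof.
\end{proof}

\section{Anomalous dissipation for all data}\label{sec:AD}

In this section all operators act on $L^2_0$, and $\|\cdot\|$ also denotes the
operator norm.

\begin{proof}[Proof of Theorem~\ref{thm:AD}]
We first show that $\|U(t,s)\|<1$ almost surely, for fixed $s<t$. Choose
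deterministic times $s<r_0<r_1<\dots<t$, and put
\[
 \mathcal V_i=\{f\in L^2_0:\|U(r_i,s)f\|=\|f\|\}
 =\ker\big(\mathrm{Id}-U(r_i,s)^*U(r_i,s)\big).
\]
These spaces decrease with $i$. They are finite-dimensional, because
$U(r_0,s)$ is compact.

The orthogonal projection onto $\mathcal V_i$ is the strong limit of the powers
of $U(r_i,s)^*U(r_i,s)$, so it is $\F_{r_i}$-measurable. On the event
$\{\mathcal V_i\ne0\}$, choose an $\F_{r_i}$-measurable unit vector
$f\in\mathcal V_i$, by normalizing the first nonzero projection of a fixed
basis. Divide $[r_i,r_{i+1}]$ into $n$ equal steps of length at most one. As
long as $U(\cdot,s)f$ has lost no variance, it is nonconstant and its structure
function is positive. By \eqref{eq:prob}, the probability that no step loses
variance is at most $(1-c)^n$. Since $n$ is arbitrary,
$f\notin\mathcal V_{i+1}$ almost surely.

Thus $\dim\mathcal V_i$ decreases strictly until it reaches zero. So no unit
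vector keeps its norm under $U(t,s)$. A compact operator attains its norm, and
hence $\|U(t,s)\|<1$.

By Theorem~\ref{thm:limit}(b), $\|U^\mu(t,s)\|\to\|U(t,s)\|$ as
$\mu\downarrow0$. For $\mu\ge\mu_0>0$, Poincar\'e's inequality gives
\begin{equation}\label{eq:poinc}
 \|U^\mu(t,s)\|\le e^{-4\pi^2\mu_0(t-s)}.
\end{equation}
Therefore $\Lambda(s,t)<1$ almost surely for all rational $s<t$. Enlarging the
interval does not increase $\Lambda$, so this holds for all $s<t$. The
dissipation bound follows from the energy identity.

For the exponential decay we return to the notation of \eqref{eq:sob}. For
$(s,t)\in\mathcal R$,
\[
 \|U^\mu(r+2h,r-2h)\|\le\|U(t,s)\|_\HS+z(\mu).
\]
Also $\sup_{\mu\le\mu_0}z^2\le\int_0^{\mu_0}|(z^2)'|$. Average over
$\mathcal R$, and use Lemma~\ref{lem:nash} and \eqref{eq:sob}. Taking first $h$
a large multiple of $\tau_{j_0}$, and then $\mu_0$ small, we get for every $r$
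\[
 \E\sup_{\mu\le\mu_0}\|U^\mu(r+2h,r-2h)\|\le\tfrac14 .
\]
So this supremum is at most $\frac12$ with probability at least $\frac12$.
Together with \eqref{eq:poinc}, this gives $\E\Lambda(r-2h,r+2h)\le1-c$. By
(V1), the variables $\Lambda(4ih,4(i+1)h)$, $i\in\Z$, are independent. Since
$\Lambda$ is submultiplicative and at most one,
$\E\Lambda(s,t)\le Ce^{-c(t-s)}$.
\end{proof}

The last step is the known passage from anomalous dissipation to nonuniqueness
in the opposite direction of time; compare \cite{DEIJ,Ro}.

\begin{proof}[Proof of Theorem~\ref{thm:select}(c)]
Let $s<T$, and let $g\ne0$ be bounded with mean zero. The function
$t\mapsto U(T,t)^*g=\overline U(-t,-T)g$ is bounded and solves \eqref{eq:tr}
with $F=0$. So does
\[
 w(t)=U(T,t)^*g-U(t,s)U(T,s)^*g .
\]
We have $w(s)=0$, while $\|w(T)\|\ge(1-\Lambda(s,T)^2)\|g\|>0$.
\end{proof}

\end{document}
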